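\documentclass[a4paper,oneside,12pt]{amsart}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}

\newtheorem*{ClassicalTheorem}{Theorem}
\newtheorem*{Question}{Question}
\newtheorem*{TheoremZero}{Theorem 0}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\scrH}{\mathscr{H}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\cB}{\overline{B}}
\newcommand{\bV}{\overline{V}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
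\DeclareMathOperator{\cl}{cl}

\title[Removable sets for minimal surfaces]{Sets of zero length are removable for minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a minimal surface in the complement of a closed set of zero length has locally finite area and is stationary across that set. Nothing is assumed about its codimension, topology, stability or area, and the result holds for $2$-dimensional varifolds with bounded or integrable mean curvature. This is the analogue for minimal surfaces of Shiffman's extension theorem for complex curves, and the size condition is sharp. The proof excises the singular set by means of $2$-plurisubharmonic functions which are locally constant near it. We construct them from the fact that a certain sum of mountain pass levels is superharmonic under linear perturbations. As applications, embedded minimal surfaces of finite genus in $\R^3$ extend smoothly across closed sets of zero length, and Shiffman's theorem holds for pseudoholomorphic curves.
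\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Many theorems on removable singularities rest on Stokes' Theorem: one cuts out a neighbourhood of the singular set and shows that the new boundary contributes nothing in the limit. Let $\scrH^s$ denote Hausdorff measure, and say that a set $A$ has \emph{zero length} if $\scrH^1(A)=0$. The model result is the following.

\begin{ClassicalTheorem}[Painlev\'e]
Let $A$ be a relatively closed subset of zero length of an open set $U\subset\mathbb{C}$. Every bounded holomorphic function on $U\setminus A$ extends holomorphically to $U$.
\end{ClassicalTheorem}

An $\scrH^{m-1}$ null set should likewise be too small to act as the boundary of a minimal variety of dimension $m\geq2$. This leads to the extension problem for minimal varieties, whose study goes back to R.~Harvey and H.~B.~Lawson \cite{HL75}.

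\begin{Question}
Let $A$ be a relatively closed subset of an open set $U\subset\Rn$ with $\scrH^{m-1}(A)=0$, and let $M$ be an $m$-dimensional minimal variety in $U\setminus A$. Does $M$ have locally finite area in $U$, and is it stationary in $U$?
\end{Question}

Two classical families of results suggest a positive answer. The first concerns graphs of codimension one. L.~Bers \cite{Bers} showed that solutions of the minimal surface equation in two variables have no isolated singularities. His theorem was extended to $\scrH^{m-1}$ null sets by J.~C.~C.~Nitsche \cite{Nitsche} for $m=2$, and by E.~De Giorgi and G.~Stampacchia \cite{DGS} and L.~Simon \cite{Simon} in general. The second concerns complex varieties.

\begin{TheoremZero}[Shiffman \cite{Shiffman}]
Let $A$ be a relatively closed subset of an open set $U\subset\mathbb{C}^n$ with $\scrH^{2k-1}(A)=0$. The closure in $U$ of an analytic subset of $U\setminus A$ of pure dimension $k$ is analytic.
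\end{TheoremZero}

In both cases, a projection controls the number of sheets. For a general minimal variety there is no such projection. If the area in balls of radius $r$ is assumed to be $O(r^m)$, a cut-off argument answers the Question, but the monotonicity formula cannot supply this bound before $A$ has been removed. Without an area bound, one can use the subharmonicity on $M$ of $-|x-a|^{2-m}$, or of $\log|x-a|$ if $m=2$. This method is confined to polar sets, which have dimension at most $m-2$. We refer to \cite{HL75,Gulliver} for the classical removability theorems, which cover isolated points of surfaces in particular. We know of no earlier theorem which removes all closed sets of a given positive dimension from an arbitrary minimal surface.

Zero length is also the expected threshold in the theory of embedded surfaces. The Fundamental Singularity Conjecture of W.~H.~Meeks, J.~P\'erez and A.~Ros (see \cite{MP}) predicts that a minimal lamination of $\R^3\setminus A$ extends across $A$ when $A$ is closed and has zero length. Their removability theorems in \cite{MPR} concern isolated points and closed countable sets.

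In this paper we answer the Question for $m=2$, in every codimension. We work with varifolds, as in \cite{Allard}. Let $G(n,2)$ be the space of $2$-planes in $\Rn$, and let $\tr_PS$ be the trace of a matrix $S$ on $P\in G(n,2)$. A \emph{$2$-varifold} $V$ in an open set $U$ is a Radon measure on $U\times G(n,2)$. Its projection to $U$ is denoted by $\|V\|$, and its \emph{first variation} is
\[
\delta V(X)=\int \tr_P DX(x)\dd V(x,P),\qquad X\in C_c^\infty(U,\Rn).
\]
The varifold is \emph{stationary} if $\delta V=0$. When $\delta V$ is represented by a vector valued Radon measure, $\|\delta V\|$ denotes its total variation. For a properly immersed surface, $\|V\|$ is the area measure and $\|\delta V\|$ is bounded by the integral of the norm of the mean curvature.

The Question is related to the notion of disposable set, introduced by A.~Julia \cite{Julia} to prove Stokes' Theorem on singular integral currents. A set is \emph{disposable} in a current if it can be excised by removing pieces whose mass tends to zero while their boundary mass stays bounded. It is \emph{strongly disposable} if the boundary mass tends to zero as well. We use the following smooth version of the second notion. A compact set $K$ is \emph{strongly disposable in $V$} if, for every $\epsilon>0$ and every open neighbourhood $W$ of $K$, there is $\chi\in C_c^\infty(W,[0,1])$ with
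\[
\chi=1\text{ near }K\qquad\text{and}\qquad\int(\chi+|\nabla\chi|)\dd\|V\|<\epsilon .
\]
Our main result is the following.

\begin{MainTheorem}[Removability Theorem]\label{thm:main}
Let $U\subset\Rn$ be open and let $A\subset U$ be a relatively closed set of zero length. Let $V$ be a $2$-varifold in $U\setminus A$ such that
\begin{equation}\label{eq:hyp}
\|\delta V\|\leq h\|V\|+\nu\qquad\text{in }U\setminus A,
\end{equation}
where $h\geq0$ is a constant and $\nu$ is a Radon measure on $U$. Then:
\begin{enumerate}[label=(\roman*)]
\item\label{main:mass} $\|V\|(K\setminus A)<\infty$ for every compact $K\subset U$, so that the extension $\bV$ of $V$ by zero is a varifold in $U$;
\item\label{main:var} $\delta\bV$ is the extension by zero of the measure $\delta V$;
\item\label{main:disp} if $\nu=0$, every compact subset of $A$ is strongly disposable in $\bV$.
\end{enumerate}
In particular, if $V$ is stationary in $U\setminus A$, then $\bV$ is stationary in $U$.
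\end{MainTheorem}

No rectifiability and no density bound are assumed. The condition on $A$ cannot be weakened to finite or small length, since a flat disc is stationary in the complement of its boundary circle. Some condition on the first variation is also needed: by \cite[Theorem B]{Julia}, even a point can fail to be disposable in a $2$-dimensional integral current.

The criterion for disposability in \cite{Julia} is a bound on the Minkowski content of the singular set with respect to the mass measure. Here that measure is not even known to be finite. Our excision resembles that of \cite{Julia} in having bounded cost, but we excise with vector fields instead of cut-off functions. Our fields are bounded and vanish near $A$. Their derivatives are large, but their divergence along every $2$-plane is nonnegative, so the uncontrolled term can be discarded.

For a symmetric matrix $S$, let $\Lambda(S)=\min_P\tr_PS$ be the sum of its two smallest eigenvalues. Functions with $\Lambda(D^2v)\geq0$ are called $2$-plurisubharmonic, see \cite{HL13}. The fields we need come from the next theorem.

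\begin{MainTheorem}\label{thm:barrier}
Let $A\subset\Rn$ be a compact set of zero length and let $h\geq0$. There is $\varrho>0$ such that, for every $y\in\Rn$, the function $|x-y|^2/2$ is a uniform limit on $B(y,\varrho)$ of smooth functions $v$ satisfying
\begin{equation}\label{eq:barrier}
|\nabla v|\leq1,\qquad \Lambda(D^2v)\geq h|\nabla v|,
\end{equation}
and such that $\nabla v=0$ in a neighbourhood of $A\cap B(y,\varrho)$.
\end{MainTheorem}

The core of the proof is a lower bound for supersolutions of a degenerate elliptic equation which holds only outside finitely many balls (Theorem \ref{thm:estimate}). The error in this bound is the sum of the radii, whatever the number and the position of the balls. As in the Alexandrov--Bakelman--Pucci method \cite[Section 9.1]{GT}, we subtract a linear function $p\cdot x$ and let $p$ vary. We then follow the mountain passes rather than the minima, and show that the total depth of the wells is superharmonic in $p$. The bookkeeping of wells and passes is that of Kruskal's algorithm \cite{Kruskal} and of the elder rule in persistent homology \cite{EH}. A related use of topology averaged over directions appears in P.~M.~Topping's work on diameter bounds \cite{Topping}.

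The last statement collects the consequences for classical surfaces. All maps from Riemann surfaces are assumed to be nonconstant on each component.

\begin{MainTheorem}\label{thm:surfaces}
In each statement, $A$ is a closed subset of zero length of the ambient manifold.
\begin{enumerate}[label=(\arabic*)]
\item\label{surf:riem} A properly immersed minimal surface in $\calN\setminus A$, where $\calN$ is a smooth Riemannian manifold, has locally finite area in $\calN$ and is stationary in $\calN$.
\item\label{surf:genus} Let $U\subset\Rn$ be open, let $\Sigma$ be a Riemann surface whose components have finite genus, and let $f:\Sigma\to U\setminus A$ be proper, conformal and harmonic. Then $\Sigma$ is a dense open subset of a Riemann surface $\widehat\Sigma$, and $f$ extends to a proper conformal harmonic map $\hat f:\widehat\Sigma\to U$ with $\hat f^{-1}(A)=\widehat\Sigma\setminus\Sigma$.
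\item\label{surf:emb} Let $U\subset\R^3$ be open. The closure in $U$ of a properly embedded minimal surface of finite genus in $U\setminus A$ is a smooth embedded minimal surface.
\item\label{surf:J} Let $(\calN,J)$ be a smooth almost complex manifold and let $f:\Sigma\to\calN\setminus A$ be a proper $J$-holomorphic curve. Then $f$ defines a current of locally finite mass and without boundary in $\calN$. The closure of $f(\Sigma)$ is a smooth embedded $J$-holomorphic curve outside a discrete subset of $\calN$.
\end{enumerate}
\end{MainTheorem}

Statement \ref{surf:emb} proves the Fundamental Singularity Conjecture for properly embedded surfaces of finite genus. We do not prove that conjecture in general. Nor do we answer the Question for $m\geq3$. In that range $A$ may contain a segment, so the analogue of Theorem \ref{thm:barrier} is false and a different construction would be needed.

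\subsection*{Summary of the paper}
Section \ref{sec:prelim} fixes the notation and recalls a few tools. The mountain pass estimate is proved in Section \ref{sec:pass}, and Theorem \ref{thm:barrier} is deduced from it in Section \ref{sec:barrier}. Section \ref{sec:removable} contains the proof of Theorem \ref{thm:main}, and Section \ref{sec:surfaces} that of Theorem \ref{thm:surfaces}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\geq2$. Open and closed balls are written $B(x,r)$ and $\cB(x,r)$, and $\cl E$ is the closure of $E$. We identify a plane $P$ with the orthogonal projection onto it. The function $\Lambda$ is concave and nondecreasing, and $\Lambda(S)\geq0$ implies $\tr S\geq0$. A function is \emph{locally constant near $K$} if its gradient vanishes in a neighbourhood of $K$.

\begin{Lemma}\label{lem:null}
Let $K\subset\Rn$ be a compact set of zero length.
\begin{enumerate}[label=(\roman*)]
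\item\label{null:cover} $K$ is covered by the interiors of finitely many pairwise disjoint closed balls, each meeting $K$, whose radii have arbitrarily small sum.
\item\label{null:approx} Every $\varphi\in C_c^\infty(\Rn,[0,1])$ is a uniform limit of functions $\varphi_j\in C_c^\infty(\Rn,[0,1])$ which are locally constant near $K$ and satisfy $|\nabla\varphi_j|\leq\sup|\nabla\varphi|$. For large $j$, the support of $\varphi_j$ lies in any given neighbourhood of $\spt\varphi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Cover $K$ by finitely many open balls centred in $K$ whose radii have small sum. Two balls whose closures meet can be replaced by a ball containing both, without increasing this sum. Repeating this gives \ref{null:cover}.

The union $Z\subset\R$ of the coordinate projections of $K$ is compact and Lebesgue null. Choose smooth $\theta_j:\R\to[0,1]$, vanishing near $Z$, with $\int(1-\theta_j)<1/j$. Then $\psi_j(s)=\int_0^s\theta_j$ satisfies $|\psi_j(s)-s|<1/j$, and \ref{null:approx} holds with $\varphi_j(x)=\varphi(\psi_j(x_1),\dots,\psi_j(x_n))$.
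\end{proof}

\begin{Definition}
Let $A\subset\Rn$ be compact, $h\geq0$, and let $B$ be an open ball. An \emph{$(A,h)$-barrier on $B$} is a smooth function on $B$ which satisfies \eqref{eq:barrier} and is locally constant near $A\cap B$. The set of uniform limits of such functions is denoted by $\calB(A,h,B)$.
\end{Definition}

We use the usual regularized maximum. For $\eta>0$, let $\vartheta_\eta$ be a smooth convex function equal to $|s|$ for $|s|\geq\eta$, and put
\[
\max\nolimits_\eta(v_1,v_2)=\tfrac12\bigl(v_1+v_2+\vartheta_\eta(v_1-v_2)\bigr).
\]
This function $v$ is within $\eta$ of $\max(v_1,v_2)$, with equality where $|v_1-v_2|\geq\eta$. At each point there is $a\in[0,1]$ such that
\[
\nabla v=a\nabla v_1+(1-a)\nabla v_2,\qquad D^2v\geq aD^2v_1+(1-a)D^2v_2 .
\]
Hence $\max_\eta$ preserves \eqref{eq:barrier} and local constancy near $A$. Convex combinations do so too, which proves the next lemma.

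\begin{Lemma}\label{lem:cone}
The set $\calB(A,h,B)$ is convex and contains $0$. It is stable under uniform limits, addition of constants and finite maxima.
\end{Lemma}

Finally, we need the classical solvability of Bellman equations, which follows from the Evans--Krylov estimates.

\begin{Theorem}[see {\cite[Theorem 17.18]{GT}}]\label{thm:bellman}
Let $\Omega\subset\Rn$ be a smooth bounded domain. Let $(a_\alpha,b_\alpha,c_\alpha)$ be a countable family of symmetric matrix fields, vector fields and functions, bounded in $C^2(\cl\Omega)$, with $a_\alpha\geq\epsilon I$ for some $\epsilon>0$. For any continuous boundary data, the Dirichlet problem for
\[
\inf_\alpha\bigl(\tr(a_\alpha D^2u)+b_\alpha\cdot\nabla u+c_\alpha\bigr)=0
\]
has a solution $u\in C^2(\Omega)\cap C^0(\cl\Omega)$.
\end{Theorem}

\section{A mountain pass estimate}\label{sec:pass}

From now on $h_0=1/(2n)$ and $D=\cB(0,1)$. This section is devoted to the following estimate.

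\begin{Theorem}\label{thm:estimate}
There is $c=c(n)>0$ with the following property. Let $B_i=\cB(x_i,r_i)$, $i=0,\dots,N$, with $N\geq1$, be pairwise disjoint balls in $\cB(0,1/4)$ such that $0\in B_0$. Put
\[
\sigma=\sum_{i=0}^Nr_i,\qquad \Omega=B(0,1)\setminus\bigcup_{i=0}^NB_i .
\]
Let $u:D\to[0,1]$ be continuous, of class $C^2$ in $\Omega$, and suppose that
\begin{enumerate}[label=(\roman*)]
\item\label{est:bdry} $u=1$ on $\partial D$ and $u(x)\leq2|x|$ in $D$;
\item\label{est:conn} $\{u<t\}$ is connected for every $t>0$;
\item\label{est:super} $\Lambda(D^2u)\leq h_0|\nabla u|$ at each point of $\Omega$ where $|\nabla u|\leq1$.
\end{enumerate}
Then $u(x)\geq c|x|-5\sigma$ for all $x\in D$.
\end{Theorem}

We first dig a shallow well around each ball, subtract a quadratic polynomial, and define the total depth $\Pi$ of the wells. By \ref{est:conn}, $\Pi$ is small when the polynomial is zero. We show that $\Pi$ is superharmonic in the linear coefficient (Lemma \ref{lem:superharmonic}), and that the quadratic coefficient can be traded for a change in the linear one (Lemma \ref{lem:depth}). It follows that $\Pi$ stays small on average, and this gives the theorem.

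\subsection{Wells and passes}
Let $\delta\in(0,\sigma]$, to be chosen later, and put
\[
c_i=\min_{B_i}u-\delta,\qquad g_i=c_i+L\dist(\cdot,B_i),\qquad w=\min(u,g_0,\dots,g_N).
\]
Here $L\geq1$ is so large that $g_i>1$ on $\partial D$ and on every $B_j$ with $j\neq i$. Then $w\leq u$ in $D$, $w=1$ on $\partial D$, and $w=g_i$ in a neighbourhood of $B_i$. Since $u(0)=0$, we have $c_0=-\delta$.

For $p\in\Rn$ and $\kappa\geq0$, let
\[
q_{p,\kappa}(x)=p\cdot x+\tfrac{\kappa}{2}|x|^2,\qquad f_{p,\kappa}=w-q_{p,\kappa}.
\]
We drop the parameters when they are fixed. Note that $|\nabla q|\leq|p|+\kappa$ in $D$. In the complete graph on $\{0,\dots,N\}$, give the edge $\{i,j\}$ the weight
\[
e_{ij}(p,\kappa)=\inf\Bigl\{\max_\gamma f_{p,\kappa}\ :\ \gamma\text{ is a path in $D$ from $B_i$ to $B_j$}\Bigr\}.
\]
The \emph{total depth} is the continuous function
\begin{equation}\label{eq:Pi}
\Pi(p,\kappa)=\min_{\mathcal T}\sum_{\{i,j\}\in\mathcal T}e_{ij}(p,\kappa)-\sum_{i=1}^Nf_{p,\kappa}(x_i),
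\end{equation}
where $\mathcal T$ ranges over the spanning trees. By \cite{Kruskal}, a minimal tree is obtained as follows. List the edges by increasing weight, breaking ties in any way, and keep an edge if and only if its endpoints are not yet joined by earlier edges.

To split $\Pi$ among the wells, we order the vertices. The vertex $0$ comes first, and the others follow by increasing value of $f(x_i)$, ties being broken by the index. For $i\geq1$, let $d_i$ be the least $t$ such that a chain of edges of weight at most $t$ joins $i$ to an earlier vertex. Put
\[
\ell_i(p,\kappa)=d_i-f_{p,\kappa}(x_i).
\]
These are locally bounded Borel functions.

\begin{Lemma}\label{lem:depth}
For all $p\in\Rn$, $\kappa,\tau\geq0$ and $i\geq1$,
\[
\Pi=\sum_{i=1}^N\ell_i,\qquad \ell_i(p,\kappa)\geq-(|p|+\kappa)r_i,\qquad \ell_i(p,\kappa+\tau)\leq\ell_i(p+\tau x_i,\kappa).
\]
\end{Lemma}

\begin{proof}
Let $k(t)$ be the number of components of the graph formed by all vertices and the edges of weight at most $t$. Kruskal's tree has exactly $k(t)-1$ edges of weight greater than $t$. Also, $d_i>t$ if and only if $i$ is the first vertex of its component, and this happens for exactly $k(t)-1$ indices $i\geq1$. So the $d_i$ are the weights of the edges of the tree, which gives the first assertion.

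Every edge at $i$ has weight at least $\min_{B_i}f\geq f(x_i)-(|p|+\kappa)r_i$. This gives the second assertion.

For the third, let $F_1=f_{p,\kappa+\tau}$ and $F_2=f_{p+\tau x_i,\kappa}$. Then
\[
F_1(x)-F_1(x_i)=F_2(x)-F_2(x_i)-\tfrac\tau2|x-x_i|^2\leq F_2(x)-F_2(x_i).
\]
Hence all weights, measured from the value at $x_i$, are no larger for $F_1$ than for $F_2$. Moreover, every vertex which precedes $i$ for $F_2$ also precedes it for $F_1$.
\end{proof}

\subsection{The total depth is superharmonic}
Call $(p,\kappa)$ \emph{admissible} if
\[
|p|+\kappa<\tfrac14\qquad\text{and}\qquad h_0(|p|+\kappa)<2\kappa .
\]
For such a pair, \ref{est:bdry} gives
\begin{equation}\label{eq:levels}
f\leq\tfrac9{16}\ \text{ on }\cB(0,\tfrac14),\qquad f\geq\tfrac34\ \text{ on }\partial D .
\end{equation}
In particular, all weights are at most $9/16$.

In $\Omega$, the function $f$ is the minimum of the $C^2$ functions $u-q$ and $g_0-q,\dots,g_N-q$, which we call its \emph{branches}. The branches $g_i-q$ have no critical points there, because $|\nabla g_i|=L>|\nabla q|$. At a critical point of $u-q$ we have $|\nabla u|\leq|p|+\kappa<1$, so \ref{est:super} yields
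\begin{equation}\label{eq:saddle}
\Lambda\bigl(D^2(u-q)\bigr)\leq h_0(|p|+\kappa)-2\kappa<0 .
\end{equation}
Consequently,
\begin{equation}\label{eq:nomin}
f\text{ has no local minimum in }\Omega .
\end{equation}

\begin{Lemma}\label{lem:superharmonic}
For fixed $\kappa$, the function $\Pi(\cdot,\kappa)$ is superharmonic on the open set of those $p$ for which $(p,\kappa)$ is admissible.
\end{Lemma}

\begin{proof}
Fix an admissible pair $(p_0,\kappa)$ and write $f=f_{p_0,\kappa}$ and $q=q_{p_0,\kappa}$. Weights are taken at $p_0$ unless otherwise stated. Let $t\leq9/16$ and $E=\{f<t\}$. By \eqref{eq:levels}, $E$ is open and relatively compact in $B(0,1)$. We begin by describing a single pass.

\begin{Claim}\label{claim:local}
Let $x\in\Omega$ with $f(x)=t$. Some neighbourhood of $x$ meets only finitely many components of $E$. If two distinct components $E'$ and $E''$ have $x$ in their closures, there are $y'\in E'$, $y''\in E''$ and a harmonic polynomial $H$ with $H(p_0)=t$ such that, for all $p$ near $p_0$, the points $y'$ and $y''$ are joined by a path on which $f_{p,\kappa}\leq H(p)$.
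\end{Claim}

\begin{proof}[Proof of Claim \ref{claim:local}]
Call a branch \emph{active} if it equals $t$ at $x$. Near $x$, the set $E$ is the union of the sets $\{\psi<t\}$ over the active branches $\psi$. We write $\xi=p-p_0$, so that $f_{p,\kappa}(y)\leq\psi(y)-\xi\cdot y$ for every branch $\psi$. Below, $s_0>0$ is small and fixed.

Let $\psi$ be active with $\nabla\psi(x)\neq0$, and choose a unit vector $v_\psi$ with $v_\psi\cdot\nabla\psi(x)<0$. The points $x+sv_\psi$, $0<s\leq s_0$, lie in one component $E_\psi$ of $E$. Every $y$ close enough to $x$ with $\psi(y)<t$ belongs to $E_\psi$. Indeed, $\psi$ decreases along the segment from $y$ to $y+s_0v_\psi$, and the latter point is close to $x+s_0v_\psi$.

\emph{Case 1: no active branch is critical at $x$.} Then only the components $E_\psi$ meet a small neighbourhood of $x$. If $E'=E_{\psi'}$ and $E''=E_{\psi''}$, take the broken line from $y'=x+s_0v_{\psi'}$ to $x$ and then to $y''=x+s_0v_{\psi''}$. For small $\xi$, the functions $\psi'(y)-\xi\cdot y$ and $\psi''(y)-\xi\cdot y$ decrease as $y$ moves away from $x$ along the respective segments. So we can take $H(p)=t-\xi\cdot x$.

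\emph{Case 2: the branch $\phi=u-q$ is active and critical at $x$.} Let $\lambda_1\leq\lambda_2$ be the two smallest eigenvalues of $D^2\phi(x)$, with orthonormal eigenvectors $v_1,v_2$. By \eqref{eq:saddle}, there is $\mu$ with $\max(\lambda_2,0)<\mu<-\lambda_1$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
\phi(x+s_1v_1+s_2v_2)\leq t+\tfrac\mu2(s_2^2-s_1^2)\qquad\text{for }|s_1|,|s_2|\leq s_0 .
\end{equation}
Since $\lambda_1<0$, we have $\phi<t$ on two narrow truncated open cones with vertex $x$ and axes $\pm v_1$. Let $E_\pm$ be the components of $E$ containing these cones. They contain the points $x\pm s_0v_1$.

We check that no other component meets a small neighbourhood of $x$. Near $x$, the function $\phi$ is concave in the direction $v_1$. If $y$ is close to $x$ and $\phi(y)<t$, then $\phi$ is nonincreasing along one of the two segments from $y$ to $y\pm s_0v_1$, so $y\in E_+\cup E_-$. If $\psi$ is another active branch, then $\nabla\psi(x)\neq0$, so one of the two cones contains a direction in which $\psi$ has negative derivative at $x$. Hence $E_\psi$ is $E_+$ or $E_-$.

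We may thus assume that $E'=E_-$ and $E''=E_+$, and take $y'=x-s_0v_1$ and $y''=x+s_0v_1$. Put $\xi_k=\xi\cdot v_k$ and $s_2=\xi_2/\mu$. On the segment $\{x+s_1v_1+s_2v_2:|s_1|\leq s_0\}$, estimate \eqref{eq:taylor} gives, for small $\xi$,
\begin{align*}
f_{p,\kappa}&\leq t-\xi\cdot x+\bigl(-\tfrac\mu2s_1^2-\xi_1s_1\bigr)+\bigl(\tfrac\mu2s_2^2-\xi_2s_2\bigr)\\
&\leq t-\xi\cdot x+\frac{\xi_1^2-\xi_2^2}{2\mu}=:H(p).
\end{align*}
The polynomial $H$ is harmonic. Join the endpoints of the segment to $y'$ and $y''$ by segments of length $|s_2|$. On these, $f_{p,\kappa}<H(p)$ for $p$ near $p_0$, because $f(y')$ and $f(y'')$ are less than $t$.
\end{proof}

Call an edge $\{i,j\}$ \emph{good} if there is a harmonic polynomial $H$ such that $e_{ij}(p,\kappa)\leq H(p)$ for $p$ near $p_0$, with equality at $p_0$.

\begin{Claim}\label{claim:chain}
The endpoints of an edge of weight $t$ are joined by a chain of edges, each of which either has weight less than $t$, or is good and has weight $t$.
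\end{Claim}

\begin{proof}[Proof of Claim \ref{claim:chain}]
Partition the vertices into classes, two vertices being equivalent if they are joined by a chain of edges of weight less than $t$. Every component of $E$ contains a local minimum of $f$, so it meets one of the balls by \eqref{eq:nomin}. The balls which it meets have equivalent indices. For a class $I$, let $E_I$ be the union of the components of $E$ which meet a ball with index in $I$, and put
\[
Z_I=\cl E_I\cup\bigcup_{l\in I}B_l .
\]
The open sets $E_I$ partition $E$. By \eqref{eq:levels} and \eqref{eq:nomin}, the compact sets $Z_I$ cover $\{f\leq t\}$.

Suppose that $x\in Z_I\cap Z_J$ with $I\neq J$. We first show that $x$ lies in none of the balls. Assume that $x\in B_l$. Near $B_l$ we have $f=g_l-q$, which decreases along the segment from a point to its projection on $B_l$. So every point of $E$ near $x$ lies in a component which meets $B_l$. Then $x$ belongs only to the set $Z$ of the class of $l$, a contradiction.

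Therefore $x\in\Omega\cap\cl E_I\cap\cl E_J$, and $f(x)=t$. Claim \ref{claim:local} provides $y'\in E_I$, $y''\in E_J$ and a polynomial $H$. Join $y'$ and $y''$, by fixed paths in $E$, to balls $B_{i'}$ and $B_{j'}$ with $i'\in I$ and $j'\in J$. On these paths, $f_{p,\kappa}<H(p)$ for $p$ near $p_0$. Hence $e_{i'j'}(p,\kappa)\leq H(p)$ near $p_0$. On the other hand, $e_{i'j'}(p_0,\kappa)\geq t$ because $I\neq J$. So $I$ and $J$ are joined by a good edge of weight $t$.

Now let $e_{ij}=t$, and suppose that the claim fails for this edge. By what precedes, the sets $Z_I$ can be split into two groups whose unions $Z'\supset B_i$ and $Z''\supset B_j$ are disjoint. Choose disjoint open neighbourhoods of $Z'$ and $Z''$. The minimum of $f$ on the complement of their union in $D$ is greater than $t$, and every path from $B_i$ to $B_j$ meets this complement. This contradicts $e_{ij}=t$.
\end{proof}

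Run Kruskal's algorithm at $p_0$, listing the good edges first among those of equal weight. By Claim \ref{claim:chain}, the resulting minimal tree has only good edges. Use this tree in \eqref{eq:Pi}, and note that $f_{p,\kappa}(x_i)$ is affine in $p$. We obtain a harmonic function which lies above $\Pi(\cdot,\kappa)$ near $p_0$ and agrees with it at $p_0$. So the continuous function $\Pi(\cdot,\kappa)$ satisfies the super-mean value inequality on all small spheres about $p_0$. As $p_0$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of the estimate}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
Put $\rho_k=2^{-k}/16$. Choose $k$ so large that $\rho_k\leq\sigma$ and $5N(3/4)^k\leq\sigma$, and take $\delta=\rho_k$ in the definition of $w$. For $0<\rho\leq1/16$, let $\Phi(\rho)$ be the average of $\Pi(\cdot,2h_0\rho)$ over $B(0,\rho)$. If $\kappa=2h_0\rho$ and $|p|<3\rho$, then $|p|+\kappa<4\rho$, so the pair $(p,\kappa)$ is admissible.

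\emph{Step 1: the initial scale.} Let $t>\min_{B_i}u$. By \ref{est:conn}, there is a path in $\{u<t\}$ from $0$ to $B_i$. As $w\leq u$, this shows that $e_{0i}(0,0)\leq c_i+\delta$. The tree with edges $\{0,i\}$ then gives $\Pi(0,0)\leq N\delta$. If $|p|<\rho_k$ and $\kappa=2h_0\rho_k$, then $|q|\leq2\rho_k$ in $D$, so each of the $2N$ terms in \eqref{eq:Pi} changes by at most $2\rho_k$. Hence
\begin{equation}\label{eq:initial}
\Phi(\rho_k)\leq5N\rho_k .
\end{equation}

\emph{Step 2: doubling the scale.} Let $\rho\leq1/32$. We apply Lemma \ref{lem:depth} with $\kappa=\tau=2h_0\rho$. The function $\ell_i(\cdot,2h_0\rho)+4\rho r_i$ is nonnegative on $B(0,3\rho)$, and $|\tau x_i|\leq h_0\rho$. Therefore
\[
\int_{B(0,2\rho)}\bigl(\ell_i(p,4h_0\rho)+4\rho r_i\bigr)\dd p\leq\int_{B(0,(2+h_0)\rho)}\bigl(\ell_i(p,2h_0\rho)+4\rho r_i\bigr)\dd p .
\]
The ratio of the volumes of these two balls is $(1+h_0/2)^n<e^{1/4}<3/2$. By Lemma \ref{lem:superharmonic}, the average of $\Pi(\cdot,2h_0\rho)$ over the larger ball is at most $\Phi(\rho)$. Summing over $i\geq1$ and writing $\sigma'=\sigma-r_0$, we get
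\[
\Phi(2\rho)+4\rho\sigma'\leq\tfrac32\bigl(\Phi(\rho)+4\rho\sigma'\bigr),\qquad\text{so that}\qquad
\frac{\Phi(2\rho)}{2\rho}\leq\frac34\,\frac{\Phi(\rho)}{\rho}+\sigma .
\]
Iterating from \eqref{eq:initial} gives $\Phi(\rho_0)/\rho_0\leq5N(3/4)^k+4\sigma\leq5\sigma$. In particular,
\begin{equation}\label{eq:final}
\Phi(\rho_0)\leq\sigma .
\end{equation}

\emph{Step 3: from the total depth to $u$.} Let $\kappa=2h_0\rho_0$ and $|p|<\rho_0$, and write $\Pi=\Pi(p,\kappa)$. By Lemma \ref{lem:depth}, $\ell_j\geq-r_j$ for all $j\geq1$, and so $\Pi\geq-\sigma$. On $B_0$ we have $|x|\leq2\sigma$, hence $f=-\delta-q\geq-2\sigma$ there.

Let $i$ be the vertex which follows $0$, so that $f(x_i)\leq f(x_j)$ for all $j\geq1$. A chain from $i$ to $0$ contains an edge at $0$, whence $d_i\geq-2\sigma$. It follows that
\[
\Pi\geq\ell_i-\sigma\geq-3\sigma-f(x_i).
\]
Thus $f\geq-4\sigma-\Pi$ on every ball $B_j$ with $j\geq1$, and the same bound holds on $B_0$ since $\Pi\geq-\sigma$. By \eqref{eq:levels} and \eqref{eq:nomin}, the minimum of $f$ over $D$ is attained in one of the balls. So, for every $x\in D$,
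\[
u(x)-p\cdot x\geq f(x)\geq-4\sigma-\Pi .
\]
As $u(x)+4\sigma+\Pi\geq0$ too, we have
\[
u(x)+4\sigma+\Pi(p,\kappa)\geq\max(p\cdot x,0).
\]
The average of the right hand side over $p\in B(0,\rho_0)$ is $c|x|$, with $c=c(n)>0$. Together with \eqref{eq:final}, this proves the theorem.
\end{proof}

\section{Barriers for sets of zero length}\label{sec:barrier}

We first construct barriers which are comparable to a cone. We then turn the cone into a paraboloid by averaging over isometries.

\subsection{Conical barriers}

\begin{Proposition}\label{prop:cone}
Let $K\subset\cB(0,1/8)$ be a compact set of zero length and let $\eta>0$. There is a $(K,h_0)$-barrier $v$ on $B(0,1/8)$ with $v(0)=0$ and $v(x)\geq c|x|-\eta$, where $c$ is the constant of Theorem \ref{thm:estimate}.
\end{Proposition}

\begin{proof}
Add to $K$ the origin and a point of $\partial B(0,1/8)$. Cover it by balls $B_0,\dots,B_N$ as in Lemma \ref{lem:null}\ref{null:cover}, with sum of radii $\sigma<\min(1/16,\eta/6)$. These balls lie in $\cB(0,1/4)$, and $N\geq1$. We number them so that $\cB(0,r)$ lies in the interior of $B_0$ for some $r>0$. Let $k\geq0$ be a smooth function which is positive exactly in the interiors of the balls.

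For $\epsilon\in(0,1)$, consider in the annulus $\Omega'=B(0,1)\setminus\cB(0,r)$ the equation
\begin{equation}\label{eq:penalized}
\Lambda(D^2u)+\epsilon\Delta u=\Bigl(h_0+\frac k\epsilon\Bigr)|\nabla u|+\frac1\epsilon\max(|\nabla u|-1,0),
\end{equation}
with $u=0$ on $\partial B(0,r)$ and $u=1$ on $\partial D$. It can be written as
\[
\inf_{P,e,s}\Bigl[\tr\bigl((P+\epsilon I)D^2u\bigr)-\Bigl(h_0+\frac{k+s}\epsilon\Bigr)e\cdot\nabla u+\frac s\epsilon\Bigr]=0,
\]
where $s\in\{0,1\}$, and $P$ and $e$ range over countable dense sets of planes and unit vectors. Let $u_\epsilon$ be the solution given by Theorem \ref{thm:bellman}, extended by $0$ to $B(0,r)$.

We check the hypotheses of Theorem \ref{thm:estimate}. The right hand side of \eqref{eq:penalized} is bounded by a constant times $|\nabla u|$. So $u_\epsilon$ solves a homogeneous, linear, uniformly elliptic equation with bounded coefficients and no term of order zero. The weak maximum and minimum principles \cite[Theorem 3.1]{GT} therefore apply on every subdomain of $\Omega'$, and $0\leq u_\epsilon\leq1$. If $0<t\leq1$, a component of $\{u_\epsilon<t\}$ not containing $\cB(0,r)$ would be a subdomain of $\Omega'$ with $u_\epsilon=t$ on its boundary. This is impossible, so \ref{est:conn} holds.

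Suppose that $u_\epsilon-2(|x|-r)$ has a positive maximum on $\cl\Omega'$. It is attained in $\Omega'$, at a point where $|\nabla u_\epsilon|=2$ and $D^2u_\epsilon\leq(2/r)I$. Then \eqref{eq:penalized} gives $2(2+n)/r\geq1/\epsilon$. Hence, for small $\epsilon$,
\begin{equation}\label{eq:upper}
0\leq u_\epsilon(x)\leq2(|x|-r)\qquad\text{in }\Omega',
\end{equation}
and \ref{est:bdry} holds.

At a point outside the balls where $|\nabla u_\epsilon|\leq1$, the equation reads $\Lambda(D^2u_\epsilon)+\epsilon\Delta u_\epsilon=h_0|\nabla u_\epsilon|$. If $\Lambda(D^2u_\epsilon)\geq0$ there, then $\Delta u_\epsilon\geq0$ and \ref{est:super} follows. Otherwise \ref{est:super} is trivial. Thus Theorem \ref{thm:estimate} gives $u_\epsilon\geq c|x|-5\sigma$.

Let $u$ be a weak-$*$ limit of $u_\epsilon$ in $L^\infty(D)$ along a sequence $\epsilon\to0$. It satisfies \eqref{eq:upper} and $u\geq c|x|-5\sigma$ almost everywhere. Fix a plane $P$ and a unit vector $e$, and put $F_\epsilon=\tr_PD^2u_\epsilon+\epsilon\Delta u_\epsilon$. By \eqref{eq:penalized},
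\[
F_\epsilon\geq h_0\partial_eu_\epsilon,\qquad\epsilon F_\epsilon\geq\partial_eu_\epsilon-1,\qquad\epsilon F_\epsilon\geq k\,\partial_eu_\epsilon .
\]
Since $F_\epsilon\to\tr_PD^2u$ as distributions in $\Omega'$, we obtain there
\begin{equation}\label{eq:limit}
\tr_PD^2u\geq h_0\partial_eu,\qquad\partial_eu\leq1,\qquad k\,\partial_eu\leq0 .
\end{equation}
As $e$ is arbitrary, the last inequality shows that $u$ is locally constant in $\Omega'\cap\{k>0\}$. By \eqref{eq:upper}, $u$ then vanishes in the whole interior of $B_0$. Hence \eqref{eq:limit} holds in $B(0,1)$.

The first two inequalities in \eqref{eq:limit} have constant coefficients, so they are preserved by mollification. Since they hold for all $P$ and $e$, the mollifications of $u$ satisfy \eqref{eq:barrier} with $h=h_0$. At a small enough scale, they are also locally constant near $K$, vanish at $0$, and are at least $c|x|-\eta$.
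\end{proof}

\subsection{From cones to paraboloids}

\begin{proof}[Proof of Theorem \ref{thm:barrier}]
If $v$ is a $(\lambda A,h_0)$-barrier and $\lambda\geq1$, then $\lambda^{-2}v(\lambda x)$ is an $(A,\lambda h_0)$-barrier on the rescaled ball. This rescaling preserves the family of paraboloids $|x-y|^2/2$. So we may assume that $h=h_0$. We write $\calB_y=\calB(A,h_0,B(y,1/16))$.

Let $(T_l)$ be a dense sequence in the isometry group of $\Rn$. Apply Proposition \ref{prop:cone} with $\eta=1/j$ to
\[
K_j=\cB(0,1/8)\cap\bigl(T_1(A)\cup\dots\cup T_j(A)\bigr).
\]
The resulting barriers are $1$-Lipschitz and vanish at $0$, so a subsequence converges uniformly on $B(0,1/8)$. The limit $u$ is $1$-Lipschitz and subharmonic, with $u(0)=0$ and $u(x)\geq c|x|$. It belongs to $\calB(T_l(A),h_0,B(0,1/8))$ for every $l$. Hence $u\circ T_l\in\calB_y$ whenever $|T_l(y)|<1/16$. By density,
\begin{equation}\label{eq:isometries}
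u\circ T\in\calB_y\qquad\text{for every $y$ and every isometry $T$ with }|T(y)|<1/16 .
\end{equation}

Let $\bar u$ be the average of $u$ over the orthogonal group. Let $\theta$ be a radial mollifier which is positive exactly in $B(0,1/32)$, and let $g=\bar u*\theta$ on $B(0,1/16)$. The function $g(\cdot-y)$ is an average of functions of the form \eqref{eq:isometries}. By Lemma \ref{lem:cone}, it belongs to $\calB_y$ for every $y$.

The function $\bar u$ is subharmonic. It is not harmonic in $B(0,1/32)$, since it has a strict minimum at $0$. So $\Delta g(0)>0$. As $g$ is smooth and radial, $\nabla g(0)=0$ and $D^2g(0)$ is a positive multiple of the identity. Choose $t\in(0,1]$ with $tD^2g\leq I$ on $B(0,1/16)$. By the inverse function theorem, there is $\varrho\in(0,1/64]$ such that every $\xi\in B(0,\varrho)$ equals $t\nabla g(z)$ for some $z\in B(0,1/32)$.

Fix $y$, and for such $\xi$ and $z$ consider on $B(y,\varrho)$ the function
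\[
G_\xi(x)=t\,g(x-y-\xi+z)-t\,g(z)+\tfrac12|\xi|^2 .
\]
Since $2\varrho+1/32\leq1/16$, Lemma \ref{lem:cone} gives $G_\xi\in\calB(A,h_0,B(y,\varrho))$. The difference $|x-y|^2/2-G_\xi(x)$ is convex, and it vanishes with its gradient at $y+\xi$. So it is nonnegative. The functions $G_\xi$ are $1$-Lipschitz, hence their maxima over finer and finer finite sets of $\xi$ converge uniformly to $|x-y|^2/2$. By Lemma \ref{lem:cone}, this paraboloid belongs to $\calB(A,h_0,B(y,\varrho))$.
\end{proof}

\section{The Removability Theorem}\label{sec:removable}

Let $U$, $A$, $V$, $h$ and $\nu$ be as in Theorem \ref{thm:main}. Statements \ref{main:mass} and \ref{main:var} are local, and they are trivial away from $A$. So we fix $a\in A$ and $R>0$ with $\cB(a,R)\subset U$, and put $A_0=A\cap\cB(a,R)$. Let $\varrho$ be given by Theorem \ref{thm:barrier} for $A_0$ and $h$. Decreasing it, we may assume that
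\[
\varrho\leq\min(R/2,1/2)\qquad\text{and}\qquad h\varrho\leq1 .
\]

\subsection{Excision}
The next lemma cuts $A$ out of the support of the field $x-y$. The field is changed only in an arbitrarily small neighbourhood of $A$, and the bounds do not depend on that neighbourhood.

\begin{Lemma}[Excision Lemma]\label{lem:excision}
Let $y\in B(a,\varrho)$ and $B=B(y,\varrho)$. Let $K\subset A\cap B$ be compact and let $W\subset B$ be an open neighbourhood of $K$. There is a smooth function $v$ on $B$ which satisfies \eqref{eq:barrier}, is locally constant near $K$, and is such that $\nabla v(x)=x-y$ outside a compact subset of $W$.
\end{Lemma}

\begin{proof}
Let $g=|x-y|^2/2$, and let $\zeta\in C_c^\infty(W)$ be equal to $1$ near $K$. On $B$ we have $|\nabla g|\leq1/2$ and $\Lambda(D^2g)-h|\nabla g|\geq1$. So $g_\eta=g+\eta(2-4\zeta)$ satisfies \eqref{eq:barrier} for small $\eta>0$. Theorem \ref{thm:barrier} gives an $(A_0,h)$-barrier $v_0$ on $B$ with $|v_0-g|<\eta$. The function $v=\max_\eta(v_0,g_\eta)$ satisfies \eqref{eq:barrier}. It equals $v_0$ where $\zeta=1$, and $g+2\eta$ where $\zeta=0$.
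\end{proof}

\subsection{Finiteness of the mass}

\begin{proof}[Proof of Theorem \ref{thm:main}\ref{main:mass}]
By Lemma \ref{lem:null}\ref{null:approx}, there is $\varphi\in C_c^\infty(B(a,\varrho),[0,1])$ which is locally constant near $A_0$ and has $\varphi(a)>0$. The support of $\nabla\varphi$ is a compact subset of $U\setminus A$, so
\[
C=\int|\nabla\varphi|\dd\|V\|+\int\varphi\dd\nu<\infty .
\]
Apply Lemma \ref{lem:excision} with $y=a$, $K=A\cap\spt\varphi$ and any $W$. The field $X=\varphi\nabla v$ has compact support in $U\setminus A$, and
\[
\tr_PDX=\varphi\tr_PD^2v+P\nabla\varphi\cdot\nabla v .
\]
From \eqref{eq:hyp} and $|\nabla v|\leq1$ we obtain
\[
\int\varphi\,\bigl(\tr_PD^2v-h|\nabla v|\bigr)\dd V(x,P)\leq C .
\]
The factor in parentheses is nonnegative, and outside $W$ it is at least $2-h\varrho\geq1$. Hence $\int_{U\setminus(A\cup W)}\varphi\dd\|V\|\leq C$. Letting $W$ decrease to $K$ gives $\int_{U\setminus A}\varphi\dd\|V\|\leq C$, so the mass of $V$ is finite near $a$.
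\end{proof}

\subsection{The first variation}

\begin{proof}[Proof of Theorem \ref{thm:main}\ref{main:var}]
Let $\mathbf m$ be the vector measure representing $\delta V$ in $U\setminus A$, extended by zero. By \ref{main:mass} and \eqref{eq:hyp}, $\mu=\|\bV\|+|\mathbf m|$ is a Radon measure on $U$, and $\mu(A)=0$. Define
\[
F(X)=\delta\bV(X)-\int X\cdot\mathrm{d}\mathbf m,\qquad X\in C_c^\infty(U,\Rn).
\]
We know that $F(X)=0$ when $\spt X\cap A=\emptyset$, and we must show that $F$ vanishes near $a$.

\begin{Claim}\label{claim:sign}
If $y\in B(a,\varrho)$ and $\varphi\in C_c^\infty(B(y,\varrho),[0,1])$, then $F\bigl(\varphi\,(x-y)\bigr)\leq0$.
\end{Claim}

\begin{proof}[Proof of Claim \ref{claim:sign}]
Suppose first that $\varphi$ is locally constant near $A_0$. Apply Lemma \ref{lem:excision} to $K=A\cap\spt\varphi$ and a neighbourhood $W$ on which $\nabla\varphi=0$. Then $F(\varphi\nabla v)=0$. The field $Y=\varphi\,(x-y-\nabla v)$ is supported in $W$ and satisfies
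\[
|Y|\leq2,\qquad\tr_PDY=\varphi\,(2-\tr_PD^2v)\leq2 .
\]
Hence $F(\varphi\,(x-y))=F(Y)\leq2\mu(W)$, which tends to $0$ as $W$ decreases to $K$.

For a general $\varphi$, let $\varphi_j$ be given by Lemma \ref{lem:null}\ref{null:approx} for the set $A_0$. It suffices to show that $F(Y_j)\to0$, where $Y_j=(\varphi-\varphi_j)(x-y)$. These fields tend to $0$ uniformly, their derivatives are uniformly bounded, and for large $j$ they are supported in a fixed compact set $S\subset B(y,\varrho)$. Let $W\subset U$ be an open neighbourhood of $A\cap S$, and let $\zeta\in C_c^\infty(W,[0,1])$ be equal to $1$ near $A\cap S$. Then $F(Y_j)=F(\zeta Y_j)$, and so
\[
\limsup_{j\to\infty}|F(Y_j)|\leq C\mu(W),
\]
with $C$ independent of $W$. The right hand side can be made arbitrarily small.
\end{proof}

Choose $y_0,\dots,y_n\in B(a,\varrho/2)$ spanning a simplex which contains a ball $B(a,2s)$. Note that $B(a,s)\subset B(y_l,\varrho)$ for every $l$. Let $e$ be a unit vector. For $x\in B(a,s)$, the barycentric coordinates $b_l(x)$ of the point $x-se$ are affine functions with values in $[0,1]$, and
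\[
se=\sum_{l=0}^nb_l(x)\,(x-y_l).
\]
Let $\varphi\in C_c^\infty(B(a,s),[0,1])$. Applying Claim \ref{claim:sign} to each $\varphi b_l$ gives $F(\varphi e)\leq0$. The same holds for $-e$, so $F(\varphi e)=0$. Such fields span $C_c^\infty(B(a,s),\Rn)$, and therefore $F$ vanishes in $B(a,s)$.
\end{proof}

\subsection{Strong disposability}

\begin{proof}[Proof of Theorem \ref{thm:main}\ref{main:disp}]
If $\nu=0$, then $\|\delta\bV\|\leq h\|\bV\|$ in $U$ by \ref{main:var}. By the monotonicity formula \cite[5.1]{Allard}, $e^{hr}r^{-2}\|\bV\|(B(x,r))$ is nondecreasing in $r$ as long as $B(x,r)\subset U$. Given a compact set $K\subset A$, we thus have $\|\bV\|(B(x,r))\leq Cr^2$ for all $x\in K$ and all small $r$.

Cover $K$ by finitely many balls $B(z_i,s_i)$ with $z_i\in K$ and $\sum_is_i$ small. Take $\chi_i\in C_c^\infty(B(z_i,2s_i),[0,1])$ equal to $1$ on $B(z_i,s_i)$, with $|\nabla\chi_i|\leq2/s_i$. The function $\chi=1-\prod_i(1-\chi_i)$ equals $1$ near $K$, is supported close to $K$, and satisfies
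\[
\int(\chi+|\nabla\chi|)\dd\|\bV\|\leq4C\sum_i(s_i^2+2s_i).
\]
This is as small as we wish.
\end{proof}

\section{Minimal surfaces and pseudoholomorphic curves}\label{sec:surfaces}

We now prove the four statements of Theorem \ref{thm:surfaces}. In each case, $V$ is the varifold defined by the surface, counted with multiplicity.

\begin{proof}[Proof of Theorem \ref{thm:surfaces}\ref{surf:riem}]
The statement is local. By Nash's theorem, we may assume that $\calN$ is a closed submanifold of an open set $U\subset\Rn$, with bounded second fundamental form. The Euclidean mean curvature of the surface is then bounded and normal to $\calN$. Theorem \ref{thm:main} applies with $\nu=0$. It shows that the area is locally finite, and that $\delta\bV(X)=0$ for every test field $X$ tangent to $\calN$.
\end{proof}

Once $A$ is known to be strongly disposable, the next proof is Painlev\'e's argument, applied to the form $\partial f$.

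\begin{proof}[Proof of Theorem \ref{thm:surfaces}\ref{surf:genus}]
By Theorem \ref{thm:main}, each component of $\Sigma$ defines a stationary varifold in $U$. By monotonicity, its mass is at least $\pi r^2$ in every ball $B(x,r)\subset U$ centred on its image. The total mass is locally finite, so each compact subset of $U$ meets the images of only finitely many components. We may therefore assume that $\Sigma$ is connected. Having finite genus, it is conformally equivalent to an open subset of a compact Riemann surface $S$, by \cite{Bochner}.

Let $B$ be an open ball with $\cl B\subset U$ and $\partial B\cap A=\emptyset$. Since $A$ has zero length, such balls cover $U$. Put $G=f^{-1}(B)$ and $Q=f^{-1}(\partial B)$. The sets $Q$ and $K=A\cap B$ are compact. By Theorem \ref{thm:main}\ref{main:disp}, there are $\chi_j\in C_c^\infty(B,[0,1])$, equal to $1$ near $K$, whose supports shrink to $K$ and such that $\int|\nabla\chi_j|\dd\|\bV\|\to0$.

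Define $\psi_j=1-\chi_j\circ f$ on $G$, and $\psi_j=0$ on $S\setminus(G\cup Q)$. As $f$ is proper, $\psi_j$ vanishes outside a compact subset of $G\cup Q$, so it is smooth on $S\setminus Q$. Moreover $\psi_j\to\mathbf 1_G$ pointwise. With respect to any conformal metric on $S$,
\begin{equation}\label{eq:painleve}
\int_G|\mathrm{d}\psi_j|\,|\mathrm{d}f|\leq2\int|\nabla\chi_j|\dd\|\bV\|\longrightarrow0 .
\end{equation}
The $\mathbb{C}^n$-valued form $\alpha=\mathbf 1_G\,\partial f$ is square integrable, because $f|_G$ has finite area. Since $\partial f$ is holomorphic on $G$, we have $\bar\partial(\psi_j\alpha)=\bar\partial\psi_j\wedge\alpha$, which tends to $0$ in $L^1$ by \eqref{eq:painleve}. So $\alpha$ agrees almost everywhere with a holomorphic form on $S\setminus Q$.

Let $\widehat G$ be the union of the components of $S\setminus Q$ which meet $G$. In $\widehat G$, this holomorphic form has a discrete zero set $Z$. Hence $G$ has full measure in $\widehat G$. By \eqref{eq:painleve}, $\mathrm{d}\psi_j\to0$ in $L^1_{\mathrm{loc}}(\widehat G\setminus Z)$. Therefore
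\[
\mathrm{d}(\mathbf 1_Gf)=\lim_j\mathrm{d}(\psi_jf)=\alpha+\bar\alpha\qquad\text{in }\widehat G\setminus Z,
\]
and $\mathbf 1_Gf$ is weakly harmonic there. It is bounded, so $f|_G$ extends to a harmonic map $\hat f:\widehat G\to\cl B$. This map is conformal by continuity.

Let $z\in\widehat G\setminus G$, and let $z_k\in G$ tend to $z$. If $\hat f(z)\notin A$, the properness of $f$ gives $z\in\Sigma$ and $f(z)\in\cl B$. Then $z\in G\cup Q$, which is false. So $\hat f(z)\in A$, and by continuity $z\notin\Sigma$.

Let $\widehat\Sigma\subset S$ be the union of the sets $\widehat G$ over all balls $B$ as above. It contains $\Sigma$ as a dense open subset, so the extensions agree on overlaps, and $\hat f^{-1}(A)=\widehat\Sigma\setminus\Sigma$. Finally, $\hat f^{-1}(B)$ lies in the closure of $G$ in $S$, which is a compact subset of $\widehat G\cup Q\subset\widehat\Sigma$. Hence $\hat f$ is proper.
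\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surfaces}\ref{surf:emb}]
We may assume that $U$ is a ball. Then $U\setminus A$ is simply connected. Indeed, given a polygonal loop in $U\setminus A$, the vertices of the cones over it which meet $A$ lie in a locally Lipschitz image of a subset of $A\times\R^2$, and this image is Lebesgue null. The surface is therefore two-sided, hence orientable, and \ref{surf:genus} applies to its inclusion map.

The set $Y$ of points with at least two preimages under $\hat f$ is contained in $A$, so it has zero length. We show that a branch point or a double point would contradict this.

Near a branch point, after a rigid motion and a topological change of parameter, $\hat f(z)=(z^k,\phi(z))\in\mathbb{C}\times\R$, with $k\geq2$ and $\phi$ continuous (see \cite[Section 1]{MW}). The function $\phi(e^{2\pi i/k}z)-\phi(z)$ has mean zero on every small circle $|z|=r$, so it vanishes somewhere on that circle. Thus $Y$ meets every thin cylinder about the vertical axis, and has positive length.

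Hence $\hat f$ is an immersion. If two of its sheets meet transversally, then $Y$ contains an arc. If they are tangent, they are graphs over their common tangent plane. By the maximum principle, the difference of the two graphs vanishes somewhere on every small circle about the point of tangency, and again $Y$ has positive length. So $\hat f$ is a proper injective immersion, and its image is the closure of the given surface.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surfaces}\ref{surf:J}]
Choose a Hermitian metric on $\calN$, with fundamental form $\omega$. By Wirtinger's inequality, $\omega$ has comass one, and $f^*\omega$ is the area form of $f$. The area and the integral of $\omega$ therefore have the same first variation at $f$. That is, $\delta V(X)=\int_\Sigma f^*(\iota_X\mathrm{d}\omega)$ for tangent fields $X$ with compact support in $\calN\setminus A$. After a local isometric embedding, as in the proof of \ref{surf:riem}, Theorem \ref{thm:main} applies with $\nu=0$. So the current $T(\cdot)=\int_\Sigma f^*(\cdot)$ has locally finite mass in $\calN$.

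Let $\beta$ be a smooth $1$-form with small compact support, and let $\chi$ be a cut-off function equal to $1$ near $A\cap\spt\beta$. By Stokes' Theorem on $\Sigma$, $T(\mathrm{d}((1-\chi)\beta))=0$. Hence
\[
|T(\mathrm{d}\beta)|=|T(\mathrm{d}(\chi\beta))|\leq C(\beta)\int(\chi+|\nabla\chi|)\dd\|\bV\| ,
\]
and Theorem \ref{thm:main}\ref{main:disp} gives $\partial T=0$.

Thus $T$ is a $2$-dimensional locally integral cycle which is semicalibrated by $\omega$, meaning that $\omega$ equals $1$ on almost all of its oriented tangent planes. By a theorem of C.~De Lellis, E.~Spadaro and L.~Spolaor \cite{DSS}, the support of such a current in a smooth Riemannian manifold is a smooth embedded surface outside a discrete set. This support is the closure of $f(\Sigma)$, and its tangent planes are $J$-invariant by continuity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Allard} W.~K. Allard. On the first variation of a varifold. \emph{Ann. of Math.} 95 (1972), 417--491.

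\bibitem{Bers} L.~Bers. Isolated singularities of minimal surfaces. \emph{Ann. of Math.} 53 (1951), 364--386.

\bibitem{Bochner} S.~Bochner. Fortsetzung Riemannscher Fl\"achen. \emph{Math. Ann.} 98 (1928), 406--421.

\bibitem{DGS} E.~De Giorgi and G.~Stampacchia. Sulle singolarit\`a eliminabili delle ipersuperficie minimali. \emph{Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Natur.} 38 (1965), 352--357.

\bibitem{DSS} C.~De Lellis, E.~Spadaro and L.~Spolaor. Regularity theory for $2$-dimensional almost minimal currents III: Blowup. \emph{J. Differential Geom.} 116 (2020), 125--185.

\bibitem{EH} H.~Edelsbrunner and J.~Harer. \emph{Computational Topology: An Introduction}. American Mathematical Society, 2010.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Second edition, Springer, 1983.

\bibitem{Gulliver} R.~Gulliver. Removability of singular points on surfaces of bounded mean curvature. \emph{J. Differential Geom.} 11 (1976), 345--350.

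\bibitem{HL75} R.~Harvey and H.~B. Lawson. Extending minimal varieties. \emph{Invent. Math.} 28 (1975), 209--226.

\bibitem{HL13} F.~R. Harvey and H.~B. Lawson. $p$-convexity, $p$-plurisubharmonicity and the Levi problem. \emph{Indiana Univ. Math. J.} 62 (2013), 149--169.

\bibitem{Julia} A.~Julia. A generalized Stokes' Theorem on integral currents. arXiv preprint, 2019.

\bibitem{Kruskal} J.~B. Kruskal. On the shortest spanning subtree of a graph and the traveling salesman problem. \emph{Proc. Amer. Math. Soc.} 7 (1956), 48--50.

\bibitem{MP} W.~H. Meeks III and J.~P\'erez. The classical theory of minimal surfaces. \emph{Bull. Amer. Math. Soc.} 48 (2011), 325--407.

\bibitem{MPR} W.~H. Meeks III, J.~P\'erez and A.~Ros. Local removable singularity theorems for minimal laminations. \emph{J. Differential Geom.} 103 (2016), 319--362.

\bibitem{MW} M.~J. Micallef and B.~White. The structure of branch points in minimal surfaces and in pseudoholomorphic curves. \emph{Ann. of Math.} 141 (1995), 35--85.

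\bibitem{Nitsche} J.~C.~C. Nitsche. On new results in the theory of minimal surfaces. \emph{Bull. Amer. Math. Soc.} 71 (1965), 195--270.

\bibitem{Shiffman} B.~Shiffman. On the removal of singularities of analytic sets. \emph{Michigan Math. J.} 15 (1968), 111--120.

\bibitem{Simon} L.~Simon. On a theorem of de Giorgi and Stampacchia. \emph{Math. Z.} 155 (1977), 199--204.

\bibitem{Topping} P.~M. Topping. Sharp diameter estimates via integral geometry. arXiv:2610.34367, 2026.

\end{thebibliography}

\end{document}
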